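\documentclass{amsart}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\A{\mathbb{A}}
\newcommand\W{\mathrm{W}^*}
\newcommand\cO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\artanh}{artanh}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
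\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{On the joint range of the two free entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voiculescu's free entropies satisfy $\chi\le\chi^*$, and recent examples with more than $10^{15}$ variables show that the inequality can be strict when both sides are finite. We determine all possible values of $(\chi,\chi^*)$ on Connes-embeddable $m$-tuples, for every $m\ge2$. In particular, two variables suffice, and the gap takes every value in $[0,\infty]$. We also separate the two free entropy dimensions: there is an embeddable pair with $\delta_0=1$ and $\delta^*=2$. Finally, arbitrarily large gaps occur for free Gibbs laws of polynomial potentials in two variables.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical motivation}

Voiculescu attached two entropies to a tuple $X=(X_1,\dots,X_m)$ of self-adjoint operators in a tracial von Neumann algebra. The microstates entropy $\chi$ \cite{V2} is an asymptotic log-volume of matrix tuples whose moments are close to those of $X$. The non-microstates entropy $\chi^*$ \cite{V5} is an integral of free Fisher information along the free heat flow. They give rise to dimensions $\delta_0$ and $\delta^*$.

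The entropies coincide for $m=1$, and their equality in general was part of the unification problem \cite{Vsurvey}. Biane, Capitaine, and Guionnet \cite{BCG} proved $\chi\le\chi^*$, which implies $\delta_0\le\delta^*$; see also \cite{JP}. Dabrowski \cite{Dab16} and Jekel \cite{Jek20} proved equality for classes of free Gibbs laws with convex potential.

The failure of Connes embedding \cite{MIP} yields tuples with finite $\chi^*$ and no microstates at all. The first example with $-\infty<\chi<\chi^*$ is due to OpenAI \cite{OAI}. It has a gap of at least $1/2$, and its explicit parameters use $2^{64}+1$ variables. Jekel \cite{Jek26} gave a variant with about $5.5\times10^{15}$ variables and exhibited the separation at the level of Fisher information. In both examples one variable nearly commutes with the rest, and many variables are needed for the resulting block structure to outweigh the freedom of choosing a basis.

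These papers do not treat small $m$, and do not determine how large the gap can be. Nor do they separate $\delta_0$ from $\delta^*$, and we know of no earlier embeddable tuple on which the dimensions differ. (By \cite{OAIfree}, neither dimension is an invariant of the generated algebra, but that is a different question.)

\subsection{Main results}

Put $h_m=\frac m2\log(2\pi e)$, the entropy of a standard semicircular $m$-tuple. Our main example is the limit of a diagonal matrix $X_1$ together with Gaussian band matrices, whose variance profile oscillates on the fine scales of the spectrum of $X_1$.

\begin{assumption}\label{ass:main}
Fix $m\ge2$ and $r\in\N$ with $2^r\ge2^{10}m$. Put $r_0=r$, $r_{j+1}=17r_j+1$, and $N_j=2^{r_j}$. Let $G=\{\pm1\}^{\N}$, with coordinates $\omega_l$ and Haar probability measure $|\cdot|$. Let $A=L^\infty(G)$, and let $D_j\subset A$ consist of the functions of the first $r_j$ coordinates.

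For a probability measure $\nu$ on $G$, let $\sigma_j\in D_j$ be the density of its restriction to $D_j$, let $\sigma$ be the density of its absolutely continuous part, and let $\widehat\nu(I)=\int\prod_{l\in I}\omega_l\,d\nu$ for finite $I\subset\N$. We assume that $\nu$ is \emph{admissible}, meaning that for all $j\ge0$,
\begin{equation}\label{eq:admissible}
\sigma_0=1,\qquad \sigma_j\ge2^{-j-1},\qquad |\widehat\nu(I)|\le N_j^{-8}\ \text{ whenever } I\not\subset\{1,\dots,r_j\}.
\end{equation}
Let $\lambda_\alpha$, $1\le\alpha\le N_0$, be the $(\alpha-\frac12)/N_0$-quantile of the standard semicircle law, and let $\lambda\in D_0$ take each of these values. Set
\begin{equation}
X_1=\lambda+\sum_{l>r}256^{-l}\omega_l\in A.
\end{equation}
Let $X_2,\dots,X_m$ be an $A$-valued semicircular family with covariance $\eta(b)=\nu*b$ (Definition~\ref{def:band}).
\end{assumption}

Admissible measures can be singular (Lemma~\ref{lem:admissible}). The next theorem says that $\chi$ and $\delta_0$ depend strongly on $\nu$, whereas $\chi^*$ hardly depends on it.

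\begin{theorem}\label{thm:example}
Under Assumption~\ref{ass:main}, $X$ is Connes-embeddable, $\chi(X_1)$ and $\chi^*(X)$ are finite, and
\begin{equation}\label{eq:formulas}
\chi(X)=\chi(X_1)+\frac{m-1}2\int_G\log(2\pi e\sigma),\qquad \delta_0(X)=1+(m-1)\,|\{\sigma>0\}|.
\end{equation}
As $r\to\infty$, uniformly over admissible $\nu$,
\begin{equation}\label{eq:limits}
\norm{X}_2^2\to m,\qquad \chi(X_1)\to h_1,\qquad \chi^*(X)\to h_m.
\end{equation}
\end{theorem}

It follows that the only constraints on $(\chi,\chi^*)$ are the inequality of \cite{BCG} and the characterization of semicircular families as maximizers.

\begin{theorem}\label{thm:range}
Let $m\ge2$. As $X$ ranges over Connes-embeddable self-adjoint $m$-tuples with $\norm{X}_2^2\le m$, the pair $(\chi(X),\chi^*(X))$ ranges over exactly the set
\[
\{(a,b):-\infty\le a\le b<h_m\}\cup\{(h_m,h_m)\}.
\]
\end{theorem}

\begin{theorem}\label{thm:dimension}
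Let $m\ge2$, $\eps>0$, and $\delta\in[1,m]$. There is a Connes-embeddable $m$-tuple $X$ with
\[
\norm{X}_2^2\le m,\qquad \chi^*(X)>h_m-\eps,\qquad \delta^*(X)=m,\qquad \delta_0(X)=\delta.
\]
For $\delta=1$, the algebra $\W(X)$ can be taken to be strongly $1$-bounded.
\end{theorem}

The range of $\delta$ is optimal: finite $\chi^*$ makes $X_1$ diffuse, and then embeddability gives $\delta_0\ge1$ \cite{JungHyp}. Our last result shows that convexity cannot simply be dropped from the equality theorems for free Gibbs laws.

\begin{theorem}\label{thm:Gibbs}
Let $m\ge2$ and $c>0$. There are a self-adjoint noncommutative polynomial $V$ and a tuple $X$, maximizing $\chi(X)-\tau(V(X))$ among all bounded self-adjoint $m$-tuples, such that
\[
-\infty<\chi(X)<\chi^*(X)-c.
\]
\end{theorem}

\begin{remark}
We do not know whether an embeddable tuple with finite free Fisher information can have $\chi=-\infty$. The theorems above do not address this.
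\end{remark}

\subsection{Proof techniques}

Since $X_1$ determines a basis, the microstates of $X$ can be counted by a Gaussian integral, which gives \eqref{eq:formulas}. The main work is the lower bound for $\chi^*$. Write $Y=X+\sqrt tS$, with conjugate variables $\xi_1,\dots,\xi_m$. There are two steps.
\begin{enumerate}[(1)]
\item We show that for $t\ge1/N_j$ and $i\ge2$, the variable $\xi_i$ is nearly what it would be for the coarse profile $\sigma_j$. The fine digits of $X_1$ are drowned by the noise, and the Fourier coefficients of $\nu$ are too small for polynomials in $Y$ to recover them. As in \cite[Proposition 3.2]{OAI} and \cite[\S3]{Jek26}, we expand in higher-order conjugate variables. Those papers use scalar cumulants, which requires $t$ to be large. We expand over $D_j$ and control the series by a Dyson equation in the Wiener algebra of $G$, which allows arbitrarily small $t$.
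\item We control $\xi_1$ through Voiculescu's identity $\sum_i[Y_i,\xi_i]=0$ \cite{V6}, which Dabrowski \cite{Dab10} used to rule out property $\Gamma$. The identity bounds the part of $\xi_1$ that is far from commuting with $Y_1$. The remaining part is bounded in terms of the logarithmic energy of $X_1$.
\end{enumerate}

Operator-valued semicircular families and their matrix models are due to Shlyakhtenko \cite{Sh96,Sh99}. Houdayer and Shlyakhtenko \cite{HS} used singular measures with decaying Fourier coefficients to build strongly solid factors of the same kind as ours. The principle that a singular bimodule forces $\delta_0\le1$ comes from Voiculescu \cite{V3} and Hayes \cite{Hayes}. What is new here is that such an algebra can have generators with finite, and nearly maximal, $\chi^*$.

\subsection{Organization}

\begin{itemize}
\item \S\ref{sec:prelim} collects background and constructs admissible measures.
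\item \S\ref{sec:Fisher} bounds the free Fisher information.
\item \S\ref{sec:micro} computes $\chi$ and $\delta_0$.
\item \S\ref{sec:conclusion} completes the proofs.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Free entropy}

All tuples are bounded and self-adjoint, $\norm{X}_2^2=\sum_i\tau(X_i^2)$, and $E_B$ is the trace-preserving conditional expectation onto $B$. The letter $S$ denotes a standard semicircular family free from the other variables under discussion.

We normalize Lebesgue measure on $(\mathbb M_n)_{\mathrm{sa}}$ using the inner product of $\tr_n=\frac1n\operatorname{Tr}$. For an open neighborhood $\cO$ of the law of $X$, let $\Gamma_R^{(n)}(\cO)$ be the set of matrix tuples with law in $\cO$ and operator norms at most $R$. Then
\[
\chi(X)=\inf_{\cO}\limsup_{n\to\infty}\big(n^{-2}\log\vol\Gamma_R^{(n)}(\cO)+m\log n\big)
\]
for any $R>\max_i\norm{X_i}$ \cite{V2,BB}. Hence $\chi$ is upper semicontinuous on uniformly bounded laws. If $X_1$ has spectral measure $\mu$, then \cite{V2}
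\[
\chi(X_1)=\Sigma(\mu)+\tfrac34+\tfrac12\log2\pi,\qquad \Sigma(\mu):=\iint\log|x-y|\,d\mu(x)\,d\mu(y).
\]
Let $K_\eps$ denote the covering number by $\norm{\cdot}_2$-balls of radius $\eps$. Jung's formula \cite{JungLemma} is
\[
\delta_0(X)=\limsup_{\eps\to0}\frac{\mathbb K_\eps(X)}{|\log\eps|},\qquad \mathbb K_\eps(X)=\sup_R\inf_{\cO}\limsup_{n\to\infty}n^{-2}\log K_\eps(\Gamma_R^{(n)}(\cO)).
\]
If $\mathbb K_\eps(X)\le|\log\eps|+O(1)$ and $\chi(X_1)>-\infty$, then $\W(X)$ is \emph{strongly $1$-bounded} \cite{Jung07}.

\begin{notation}
For an algebra $B$, let $B\ip{y}$ be the noncommutative polynomials in $y_1,\dots,y_m$ with coefficients in $B$. The derivation $\partial_i:B\ip{y}\to B\ip{y}\otimes B\ip{y}$ vanishes on $B$ and sends $y_j$ to $\delta_{ij}1\otimes1$. We write $\partial_if=\sum f'\otimes f''$, and $\partial_{\vec\imath}=(\partial_{i_1}\otimes\id)\circ\partial_{(i_2,\dots,i_k)}$ for $\vec\imath=(i_1,\dots,i_k)$.
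\end{notation}

The conjugate variables $\xi_i\in L^2(\W(Y))$ of $Y$ satisfy $\tau(\xi_if(Y))=\tau\otimes\tau(\partial_if(Y))$ for $f\in\C\ip{y}$. One sets $\Phi^*(Y)=\sum_i\norm{\xi_i}_2^2$ and
\begin{gather*}
\chi^*(X)=h_m+\frac12\int_0^\infty\Big(\frac m{1+t}-\Phi^*(X+\sqrt tS)\Big)dt,\\
\delta^*(X)=m+\limsup_{\eps\to0}\frac{\chi^*(X+\eps S)}{|\log\eps|}.
\end{gather*}
We use the following facts from \cite{V5}.
\begin{enumerate}[(F1)]
\item If $Y_i=Y_i'+\sqrt tS_i$, with $S_i$ free from $Y_i'$ and the other coordinates, then $\xi_i=t^{-1/2}E_{\W(Y)}S_i$. Adding a freely independent tuple to $Y$ does not increase any $\norm{\xi_i}_2$.
\item $\Phi^*(Y)\ge m^2/\norm{Y}_2^2$, with equality only for multiples of a standard semicircular family.
\item $\chi^*(X)\le\sum_i\chi(X_i)$. Scaling $X$ by $c>0$ adds $m\log c$ to $\chi^*$, as it does to $\chi$. If $\chi^*(X)$ is finite, then $\delta^*(X)=m$.
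\end{enumerate}
We also use the identity \cite{V6}
\begin{equation}\label{eq:commutator}
\sum_{i=1}^m[Y_i,\xi_i]=0.
\end{equation}
To check it, pair the left side with a monomial; the resulting sum telescopes.

\subsection{Band tuples}

\begin{definition}[See \cite{Sh99}]\label{def:band}
Let $A$ be a commutative tracial von Neumann algebra, $X_1\in A_{\mathrm{sa}}$, and $\eta:A\to A$ a normal positive map with $\tau(a\eta(b))=\tau(\eta(a)b)$. An \emph{$A$-valued semicircular family with covariance $\eta$} consists of self-adjoint elements $X_2,\dots,X_m$ of a tracial extension of $A$ such that
\begin{equation}\label{eq:SD}
E_A[X_if(X)]=\sum\eta(E_Af'(X))\,E_Af''(X)\qquad(i\ge2,\ f\in A\ip{y}).
\end{equation}
We call $X=(X_1,\dots,X_m)$ a \emph{band tuple}. If $A=L^\infty(\R,\mu)$, $X_1(x)=x$, and $\eta(b)(x)=\int\kappa(x,y)b(y)\,d\mu(y)$, we call $\kappa$ its \emph{profile}.
\end{definition}

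Such families exist, their law is determined by \eqref{eq:SD}, and $\norm{X_i}\le2\norm{\eta(1)}^{1/2}$ for $i\ge2$. Adding $\sqrt tS_i$ to each of them replaces $\eta$ by $\eta+t\tau$.

\subsection{Admissible measures and clustered spectra}

On $\{\pm1\}^{2k+1}$, consider the balanced version of a classical bent function,
\[
\varphi_k(\omega)=\omega_{2k+1}\prod_{l=1}^k\max(\omega_{2l-1},\omega_{2l}).
\]
It takes values $\pm1$ and has mean zero. Since $\max(u,v)=(1+u+v-uv)/2$ on signs, its Fourier coefficients have modulus at most $2^{-k}$.

\begin{lemma}\label{lem:admissible}
For every $r$ and $\vartheta\in[0,1]$, there is an admissible $\nu$ with $|\{\sigma>0\}|=\vartheta$. Haar measure is admissible, and the admissible measures form a convex set.
\end{lemma}

\begin{proof}
The last sentence is clear. For $j\ge1$, let $b_j$ be $\varphi_{8r_{j-1}}$ applied to the $16r_{j-1}+1$ coordinates $r_{j-1}<l\le r_j$. Let $\rho$ be the product measure that is uniform on the first $r$ coordinates and has density $1+b_j/2$ on the $j$th block. It satisfies \eqref{eq:admissible}, with the stronger bounds $\sigma_j\ge2^{-j}$ and $|\widehat\rho(I)|\le\frac12N_j^{-8}$. The $b_j$ are independent signs, with mean $1/2$ under $\rho$ and mean $0$ under Haar measure. So $\rho$ is singular by the law of large numbers, which settles $\vartheta=0$.

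For $\vartheta>0$, choose disjoint cylinder sets $C_1,C_2,\dots$ of total measure $\vartheta$ that do not involve the first $r$ coordinates. Say $1_{C_k}\in D_{j(k)}$, and put $\eps_k=2^{-k-1}N_{j(k)}^{-8}$. Take
\[
\nu=\Big(1-\sum_k\eps_k\Big)\rho+\sum_k\eps_k\frac{1_{C_k}}{|C_k|}\,d\omega.
\]
If $I\not\subset\{1,\dots,r_j\}$, only the terms with $j(k)>j$ in the last sum contribute to $\widehat\nu(I)$, and they contribute at most $\frac12N_j^{-8}$. Thus $\nu$ is admissible.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $N=2^r$ and $\mu_r=\frac1N\sum_\alpha\mu_{r,\alpha}$, where $\mu_{r,\alpha}$ is a probability measure supported within $N^{-2}$ of the quantile $\lambda_\alpha$. If $\min_\alpha\Sigma(\mu_{r,\alpha})\ge-o(N)$ as $r\to\infty$, then $\mu_r$ converges weakly to the standard semicircle law $\mu_{\mathrm{sc}}$, and $\Sigma(\mu_r)\to\Sigma(\mu_{\mathrm{sc}})$.
\end{lemma}

\begin{proof}
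Weak convergence is clear. The semicircle density is at most $1/\pi$, so points in clusters $\alpha\ne\beta$ are at distance at least $|\alpha-\beta|/N$. For $0<\delta\le1$ this gives
\[
\iint\log_+\frac\delta{|x-y|}\,d\mu_r\,d\mu_r\le o(1)+\frac2N\sum_{k\ge1}\log_+\frac{\delta N}k\le o(1)+2\delta.
\]
Since $\log|x|+\log_+(\delta/|x|)$ is continuous, the energies converge.
\end{proof}

Under Assumption~\ref{ass:main}, if two points of $G$ first differ in coordinate $l>r$, their images under $X_1$ are at distance at least $256^{-l}$. Hence $X_1$ is injective on $G$, so $\mathrm C^*(X_1)=C(G)$. Also, each cluster of its spectral measure has energy at least $-(r+2)\log256$. Therefore $\chi(X_1)$ is finite and Lemma~\ref{lem:energy} applies, giving the first two limits in \eqref{eq:limits}.

\section{Upper bound on free Fisher information}\label{sec:Fisher}

Throughout this section $Y=X+\sqrt tS$, and $\xi_i$ are its conjugate variables.

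\subsection{The semicircular coordinates}

Let $X$ be a band tuple and $Q=\W(A,X)$. We start with a form of the Wick expansion (compare \cite[\S3]{OAI} and \cite[\S3.1]{Jek26}).

\begin{lemma}\label{lem:Wick}
For $f\in A\ip{y}$ and $\vec\imath\in\{1,\dots,m\}^k$,
\[
\norm{E_Q^{\otimes(k+1)}\partial_{\vec\imath}f(Y)}_2\le t^{-k/2}\norm{f(Y)}_2.
\]
\end{lemma}

\begin{proof}
Use the Fock space decomposition
\[
L^2(Q*\W(S))=\bigoplus_{k\ge0}\ \bigoplus_{\vec\imath\in\{1,\dots,m\}^k}L^2(Q)^{\otimes(k+1)}.
\]
Here $Q$ acts on the first tensor factor, and $S_j=\ell_j+\ell_j^*$, where $\ell_j$ sends $v$ in summand $\vec\imath$ to $1\otimes v$ in summand $(j,\vec\imath)$. We claim that the $\vec\imath$-component of $f(Y)$ is $t^{k/2}E_Q^{\otimes(k+1)}\partial_{\vec\imath}f(Y)$, which implies the lemma.

The claim holds for $f=1$ and is preserved under left multiplication by $A$. To pass from $f$ to $y_jf$, use
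\begin{align*}
\partial_{\vec\imath}(y_jf)&=\delta_{ji_1}1\otimes\partial_{(i_2,\dots,i_k)}f+(y_j\otimes1^{\otimes k})\partial_{\vec\imath}f,\\
E_Q[Y_jg(Y)]&=X_jE_Qg(Y)+t(\tau\otimes E_Q)\partial_jg(Y).
\end{align*}
The three resulting terms are the actions of $\sqrt t\ell_j$, $X_j$, and $\sqrt t\ell_j^*$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $D\subset A$ be spanned by $N\ge2^{10}m$ orthogonal projections $p_\alpha$ with sum $1$ and $\tau(p_\alpha)\ge1/(2N)$. Let $s(\alpha,\beta)\ge0$ be symmetric, and put $\eta_0(b)=\sum_{\alpha,\beta}s(\alpha,\beta)\tau(p_\beta b)p_\alpha$.

Let $\A\subset A$ be an $\eta$-invariant subalgebra containing $D$ and $X_1$, with a submultiplicative norm $\norm{\cdot}_\A\ge\norm{\cdot}_\infty$ for which $\norm{p_\alpha}_\A\le1$ and $E_D$ is contractive. Suppose that
\begin{equation}\label{eq:small}
\norm{X_1-E_DX_1}_\A\le N^{-8},\qquad \norm{\eta-\eta_0}_{\A\to\A}\le N^{-8}.
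\end{equation}
Then for $t\ge1/N$ and $i\ge2$,
\[
\norm{\xi_i-E_{\W(Y)}\Xi_i}_2\le\frac1N,\qquad\text{where }\ \Xi_i=\sum_{\alpha,\beta}\frac{p_\alpha Y_ip_\beta}{s(\alpha,\beta)+t}.
\]
\end{proposition}

\begin{proof}
Put $\eta'=\eta-\eta_0$, $\eta_1=t\tau$, and $\eta_i=\eta+t\tau$ for $i\ge2$. The variables $\sqrt tS_1,Y_2,\dots,Y_m$ are $A$-valued semicircular with covariances $\eta_i$. So for all $i$,
\begin{equation}\label{eq:SDY}
E_A[Y_if(Y)]=\delta_{i1}X_1E_Af(Y)+\sum\eta_i(E_Af'(Y))\,E_Af''(Y).
\end{equation}
By induction on degree, $E_Af(Y)\in\A$ for $f\in D\ip{y}$.

\emph{Step 1: a Dyson equation.} The monomials $p_{\alpha_0}y_{i_1}p_{\alpha_1}\cdots y_{i_k}p_{\alpha_k}$ form a basis of $D\ip{y}$. Encode a linear map $F:D\ip{y}\to\A$ by the formal series
\[
\sum F(p_{\alpha_0}y_{i_1}p_{\alpha_1}\cdots y_{i_k}p_{\alpha_k})\,z_{\alpha_0}w_{i_1}z_{\alpha_1}\cdots w_{i_k}z_{\alpha_k}.
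\]
The letters $z_\alpha,w_i$ commute with the coefficients but not with each other. Call series of this shape \emph{alternating}. The product $F_1w_iF_2$ then encodes $f\mapsto\sum F_1(f')F_2(f'')$, where $\partial_if=\sum f'\otimes f''$. Linear maps on $\A$ act on series coefficientwise.

Let $R$ encode $f\mapsto E_Af(Y)$, and let $Z=\sum_\alpha p_\alpha z_\alpha$. Equation \eqref{eq:SDY} says that
\[
R=Z+Z\Big(X_1w_1+\sum_{i=1}^mw_i\eta_i(R)w_i\Big)R.
\]
Write the factor in parentheses as $B+U$, where
\[
U=(X_1-E_DX_1)w_1+\sum_{i\ge2}w_i\eta'(R)w_i.
\]
Then $B$ has coefficients in $D$, and so does the alternating series $\Omega=(1-ZB)^{-1}Z$. Consequently
\begin{equation}\label{eq:Dyson}
R=\Omega+\Omega UR,\qquad \Omega=E_DR-\Omega\,E_D(UR).
\end{equation}

\emph{Step 2: a change of letters.} Let $g_\alpha$ be the scalar series encoding $f\mapsto\tau(p_\alpha f(Y))/\tau(p_\alpha)$, so that $E_DR=\sum_\alpha p_\alpha g_\alpha$. The series $g_\alpha$ equals $z_\alpha$ plus longer alternating words. Thus the substitution $z_\alpha\mapsto g_\alpha$, $w_i\mapsto w_i$ is an automorphism of the algebra of formal series, and it restricts to a bijection of the alternating series. Every series therefore has a unique expansion $F=\sum_vF_v\,v(g,w)$ over words $v$. Let $\deg v$ be the number of letters $w_i$ in $v$, and define the submultiplicative quantities
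\[
\norm{F}_{(k)}=\sum_{\deg v\le k}\norm{F_v}_\A(2N)^{\deg v}.
\]

The series $v(g,w)=g_{\alpha_0}w_{i_1}\cdots w_{i_k}g_{\alpha_k}$ encodes the pairing of $E_Q^{\otimes(k+1)}\partial_{\vec\imath}f(Y)$ with $\bigotimes_lp_{\alpha_l}/\tau(p_{\alpha_l})$. By Lemma~\ref{lem:Wick}, its value at $f$ has modulus at most
\[
(2N)^{(k+1)/2}t^{-k/2}\norm{f(Y)}_2\le\sqrt{2N}\,(2N)^k\norm{f(Y)}_2,
\]
and it vanishes if $k>\deg f$. Hence every scalar alternating series satisfies
\begin{equation}\label{eq:dual}
|F(f)|\le\sqrt{2N}\,\sup_k\norm{F}_{(k)}\,\norm{f(Y)}_2.
\end{equation}

\emph{Step 3: a bound on $R$.} We show by induction that $\norm{\Omega}_{(k)}\le2N$ and $\norm{R}_{(k)}\le3N$. Note that $\norm{E_DR}_{(k)}\le N$ for all $k$. Every word of $U$ has positive degree, so the case $k=0$ follows from \eqref{eq:Dyson}. If the bounds hold for $k-1$, then \eqref{eq:small} gives
\[
\norm{U}_{(k)}\le N^{-8}\big(2N+(m-1)(2N)^2\cdot3N\big)\le12mN^{-5}.
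\]
Both $\norm{\Omega UR}_{(k)}$ and $\norm{\Omega E_D(UR)}_{(k)}$ are then at most
\[
\norm{\Omega}_{(k-1)}\norm{U}_{(k)}\norm{R}_{(k-1)}\le72mN^{-3}\le N.
\]
Now \eqref{eq:Dyson} gives the bounds for $k$.

\emph{Step 4: the conjugate variable.} Let $i\ge2$ and $f\in\C\ip{y}$. Applying \eqref{eq:SDY} to $p_\beta fp_\alpha$ gives
\[
\tau(p_\alpha Y_ip_\beta f(Y))=(s(\alpha,\beta)+t)\sum\tau(p_\beta f'(Y))\,\tau(f''(Y)p_\alpha)+\tau\big(\eta'(p_\beta R)w_iRp_\alpha\big)(f).
\]
Divide by $s(\alpha,\beta)+t$ and sum over $\alpha,\beta$. This yields $\tau((\Xi_i-\xi_i)f(Y))=F(f)$, where
\[
F=\sum_{\alpha,\beta}\frac{\tau\big(\eta'(p_\beta R)w_iRp_\alpha\big)}{s(\alpha,\beta)+t},\qquad
\norm{F}_{(k)}\le N^2\cdot N\cdot N^{-8}\cdot3N\cdot2N\cdot3N=18N^{-2}.
\]
Since $18\sqrt{2N}\,N^{-2}\le1/N$, the proposition follows from \eqref{eq:dual}.
\end{proof}

\subsection{The first coordinate}

In this subsection $X$ is an arbitrary tuple. Given a self-adjoint element and a continuous function $\phi$ on $\R^2$, we write $\phi\#$ for $\phi$ applied to left and right multiplication by that element.

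\begin{lemma}\label{lem:first}
Let $\mu_t$ be the spectral measure of $Y_1$, and let $\gamma>0$. Put
\[
L_\gamma(x)=\frac{\gamma^2}{\gamma^2+x^2},\qquad \psi(x)=2\int\frac{x-y}{\gamma^2+(x-y)^2}\,d\mu_t(y).
\]
Then
\begin{equation}\label{eq:first}
\norm{\xi_1}_2^2\le\iint\Big(\frac{L_\gamma(x-y)}t+\frac{\psi(x)-\psi(y)}{x-y}\Big)d\mu_t\,d\mu_t+\frac1{\gamma^2}\Big\|\sum_{i\ge2}[Y_i,\xi_i]\Big\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\ad=[Y_1,\,\cdot\,]$ is self-adjoint on $L^2$ and commutes with $E_{\W(Y)}$. From $1\le L_\gamma(x)+x^2/\gamma^2$ and (F1), we get
\[
\norm{\xi_1}_2^2\le t^{-1}\ip{S_1,L_\gamma(\ad)S_1}+\gamma^{-2}\norm{[Y_1,\xi_1]}_2^2.
\]
By \eqref{eq:commutator}, the second term is the last term of \eqref{eq:first}.

For the first term, let $\zeta(Y_1)=t^{-1/2}E_{\W(Y_1)}S_1$ be the conjugate variable of $Y_1$ alone. For polynomials $f,g$, integrate by parts in the leftmost $S_1$ of $\tau(S_1f(Y_1)S_1g(Y_1))$. With $\phi(x,y)=f(x)g(y)$, the result is
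\[
\ip{S_1,\phi\#S_1}=\iint\Big(\phi(x,y)+t\zeta(y)\frac{\phi(x,y)-\phi(y,y)}{x-y}+t\zeta(x)\frac{\phi(x,x)-\phi(x,y)}{x-y}\Big)d\mu_t\,d\mu_t.
\]
This extends to all $C^1$ functions $\phi$ by approximation. For $\phi(x,y)=L_\gamma(x-y)$, the last two terms add up to $t\int\zeta\psi\,d\mu_t$. By the definition of $\zeta$, this equals $t\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\mu_t\,d\mu_t$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $X^{(r)}$ be a uniformly bounded sequence of $m$-tuples, and let $\mu_r$ be the spectral measure of $X_1^{(r)}$. For $Y=X^{(r)}+\sqrt tS$, suppose that:
\begin{enumerate}[(i)]
\item $\mu_r\to\mu_{\mathrm{sc}}$ weakly and $\Sigma(\mu_r)\to\Sigma(\mu_{\mathrm{sc}})$;
\item $\norm{\xi_i-Y_i/(1+t)}_2\to0$ as $r\to\infty$, for each $t>0$ and $i\ge2$;
\item $\norm{\xi_i}_2^2\le Ct^{-1/4}$ for $t\le1$ and $i\ge2$, with $C$ independent of $r$.
\end{enumerate}
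Then $\liminf_r\chi^*(X^{(r)})\ge h_m$. Moreover, (iii) alone implies that
\begin{equation}\label{eq:smallt}
\Phi^*(Y)\le\frac{33}t\iint\frac{t^{1/2}}{t^{1/2}+(x-y)^2}\,d\mu_r\,d\mu_r+C't^{-3/4}\qquad(t\le1),
\end{equation}
where $C'$ depends only on $C$, $m$, and the bound on the operator norms.
\end{proposition}

\begin{proof}
Let $t\le1$ and take $\gamma=t^{1/4}$ in \eqref{eq:first}. Since $\norm{Y_1-X_1^{(r)}}\le2\sqrt t\le2\gamma$, the quantile functions of $\mu_t$ and $\mu_r$ differ by at most $2\gamma$, by Weyl's inequality. Also $L_\gamma(x)\le33L_\gamma(x')$ when $|x-x'|\le4\gamma$, and $|\psi'|\le2/\gamma^2$. Together with (iii), these facts give \eqref{eq:smallt}. Integrating, for $\delta\le1$ we obtain
\begin{equation}\label{eq:integrated}
\int_0^\delta\Phi^*(Y)\,dt\le66\iint\log\Big(1+\frac{\delta^{1/2}}{(x-y)^2}\Big)d\mu_r\,d\mu_r+4C'\delta^{1/4}.
\end{equation}
The double integral equals $\iint\log(\delta^{1/2}+(x-y)^2)\,d\mu_r\,d\mu_r-2\Sigma(\mu_r)$. By (i), it converges to the corresponding integral for $\mu_{\mathrm{sc}}$, which tends to $0$ with $\delta$. Hence
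\begin{equation}\label{eq:UI}
\lim_{\delta\to0}\limsup_{r\to\infty}\int_0^\delta\Phi^*(Y)\,dt=0.
\end{equation}

Now fix $t>0$ and $\gamma>0$, and let $r\to\infty$. For $i\ge2$, (ii) and $\tau(\xi_iY_i)=1$ give $\norm{\xi_i}_2^2\to1/(1+t)$. By (ii), the last term of \eqref{eq:first} tends to $0$. The double integral in \eqref{eq:first} converges to its value for the semicircle law $\mu$ of variance $1+t$. That law has conjugate variable $x/(1+t)$, so the limit is
\[
\frac1t\iint L_\gamma(x-y)\,d\mu\,d\mu+\frac1{1+t}\iint\frac{(x-y)^2}{\gamma^2+(x-y)^2}\,d\mu\,d\mu.
\]
Letting $\gamma\to0$ shows that $\limsup_r\Phi^*(Y)\le m/(1+t)$.

Finally, (F1) gives $\frac m{1+t}-\Phi^*(Y)\ge-\frac m{t(1+t)}$. So Fatou's lemma applies on $[\delta,\infty)$, and \eqref{eq:UI} finishes the proof.
\end{proof}

\subsection{Upper bound for the main example}

\begin{proposition}\label{prop:mainFisher}
Under Assumption~\ref{ass:main}, for $i\ge2$,
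\[
\norm{\xi_i-Y_i/(1+t)}_2\le2^{-r}\quad(t\ge2^{-r}),\qquad \norm{\xi_i}_2^2\le6t^{-1/4}\quad(0<t\le1).
\]
\end{proposition}

\begin{proof}
Let $\A$ be the Wiener algebra of $G$, with $\norm{b}_\A=\sum_I|\widehat b(I)|$. Take $D=D_j$, whose minimal projections are indexed by the group $\{\pm1\}^{r_j}$. They have norm $1$ in $\A$, and $E_D$ is contractive. Take $s(\alpha,\beta)=\sigma_j(\alpha\beta)$, so that $\eta_0=\eta E_D$.

The map $\eta-\eta_0$ is a Fourier multiplier, and its symbol is bounded by $N_j^{-8}$ by \eqref{eq:admissible}. Also $\norm{X_1-E_DX_1}_\A=\sum_{l>r_j}256^{-l}\le N_j^{-8}$. Thus Proposition~\ref{prop:key} applies for $t\ge1/N_j$. When $j=0$, we have $\Xi_i=Y_i/(1+t)$, which proves the first claim.

For general $j$, we have $\norm{p_\alpha Y_ip_\beta}_2^2=(s(\alpha,\beta)+t)N_j^{-2}$. Therefore
\[
\norm{\Xi_i}_2^2=\int_G(\sigma_j+t)^{-1}\le2^{j+1},\qquad\text{and so}\qquad\norm{\xi_i}_2^2\le6\cdot2^j.
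\]
Given $t\le1$, choose the least $j$ with $t\ge1/N_j$. Either $j=0$, or $t^{-1/4}>2^{r_{j-1}/4}\ge2^j$. This proves the second claim.
\end{proof}

\section{Microstates of band tuples}\label{sec:micro}

\subsection{Continuous profiles}

Let $\kappa:\R^2\to(0,\infty)$ be continuous and symmetric. For a tuple $X$ whose first coordinate has spectral measure $\mu$, put
\[
H_\kappa(X)=\frac{m-1}2\iint\log(2\pi\kappa)\,d\mu\,d\mu+\frac12\sum_{i\ge2}\ip{X_i,(1/\kappa)\#X_i},
\]
where $\#$ refers to multiplication by $X_1$. By polynomial approximation, $H_\kappa$ is continuous on uniformly bounded laws.

\begin{proposition}\label{prop:band}
Every tuple satisfies $\chi(X)\le\chi(X_1)+H_\kappa(X)$. If $X$ is a band tuple with profile $\kappa$, then it is Connes-embeddable, equality holds, and
\[
H_\kappa(X)=\frac{m-1}2\iint\log(2\pi e\kappa)\,d\mu\,d\mu.
\]
\end{proposition}

\begin{proof}
Given $T_1\in(\mathbb M_n)_{\mathrm{sa}}$ with eigenvalues $x_a$, let $\mathbb P_{T_1}$ be the following law on $(T_2,\dots,T_m)$. In an eigenbasis of $T_1$, take independent GUE matrices and multiply their $(a,b)$ entries by $\kappa(x_a,x_b)^{1/2}$. The density of $\mathbb P_{T_1}$ is
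\begin{equation}\label{eq:density}
n^{(m-1)n^2}\exp\big(-n^2H_\kappa(T_1,\dots,T_m)\big).
\end{equation}
Fix $R$ and $\eps>0$, and take $\cO$ so small that $|H_\kappa-H_\kappa(X)|<\eps$ on $\Gamma_R^{(n)}(\cO)$. The fiber of $\Gamma_R^{(n)}(\cO)$ over $T_1$ has probability at most $1$. By \eqref{eq:density}, its volume is at most $n^{-(m-1)n^2}e^{n^2(H_\kappa(X)+\eps)}$. Integrating over the microstates $T_1$ of $X_1$ proves the inequality.

Now let $X$ be the band tuple. Suppose the matrices $T_1$ are uniformly bounded and their spectral measures tend to $\mu$. By the genus expansion for Gaussian band matrices \cite{Sh96}, $(T_1,\dots,T_m)$ converges in law to $X$ in probability. The entries have variance $O(1/n)$, so the operator norms are bounded by a constant with probability tending to $1$. In particular $X$ is embeddable.

Fix $R$ larger than this constant. Since the convergence holds for every such sequence $T_1$, there is a neighborhood $\cO_1$ of $\mu$ with the following property: for large $n$, the fiber over each $T_1\in\Gamma_R^{(n)}(\cO_1)$ has probability at least $1/2$. By \eqref{eq:density}, its volume is at least $\frac12n^{-(m-1)n^2}e^{n^2(H_\kappa(X)-\eps)}$. This proves equality.

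The last formula holds because $\ip{X_i,\phi\#X_i}=\iint\phi\kappa\,d\mu\,d\mu$, by \eqref{eq:SD}.
\end{proof}

\subsection{The main example}

\begin{proposition}\label{prop:mainmicro}
Under Assumption~\ref{ass:main}, $X$ is Connes-embeddable and \eqref{eq:formulas} holds. If $\nu$ is singular, then $\W(X)$ is strongly $1$-bounded.
\end{proposition}

\begin{proof}
Extend the function $\kappa_j(X_1(\omega),X_1(\omega'))=\sigma_j(\omega\omega')$ to a positive continuous symmetric function on $\R^2$. Let $X^{[j]}$ be the band tuple with first coordinate $X_1$ and profile $\kappa_j$. Its covariance is $\eta E_{D_j}$. These maps are contractions converging strongly to $\eta$ on $C(G)$, so $X^{[j]}\to X$ in law by \eqref{eq:SD}. Hence $X$ is embeddable.

\emph{Entropy.} For minimal projections of $D_j$ and $i\ge2$, we have $\norm{p_\alpha X_ip_\beta}_2^2=\sigma_j(\alpha\beta)N_j^{-2}$. Thus $H_{\kappa_j}(X)=H_{\kappa_j}(X^{[j]})$, and Proposition~\ref{prop:band} gives
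\[
\chi(X)\le\chi(X^{[j]})=\chi(X_1)+\frac{m-1}2\int_G\log(2\pi e\sigma_j).
\]
By upper semicontinuity, $\chi(X^{[j]})\to\chi(X)$.

It remains to see that $\int\log\sigma_j\to\int\log\sigma$. Since $\sigma_j\ge E_{D_j}\sigma$, Jensen's inequality gives $\int\log\sigma_j\ge\int\log\sigma$. On the other hand, $\sigma_j\to\sigma$ almost everywhere by martingale convergence, and the functions $\log_+\sigma_j$ are uniformly integrable. Fatou's lemma then gives $\limsup_j\int\log\sigma_j\le\int\log\sigma$.

\emph{Upper bound for the dimension.} Put $\vartheta=|\{\sigma>0\}|$ and fix a small $\eps>0$. The measure $\nu$ is carried by a set of Haar measure $\vartheta$. So there are $j$ and a set $E$ with $1_E\in D_j$ such that $\nu(E)>1-\eps^2$ and $|E|<\vartheta+\eps$. For $i\ge2$, it follows that
\[
\sum_{\alpha\beta\notin E}\norm{p_\alpha X_ip_\beta}_2^2<\eps^2.
\]
Write $p_\alpha=f_\alpha(X_1)$ with $f_\alpha$ continuous. Fix diagonal $n\times n$ matrices $T_1^0$, with eigenvalues in the spectrum of $X_1$, converging in law to $X_1$. Then $P_\alpha=f_\alpha(T_1^0)$ are projections. The space
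\[
\mathcal V=\{T\in(\mathbb M_n)_{\mathrm{sa}}:P_\alpha TP_\beta=0\text{ whenever }\alpha\beta\notin E\}
\]
has dimension $(|E|+o(1))n^2$.

For small $\cO$ and large $n$, each $T\in\Gamma_R^{(n)}(\cO)$ can be conjugated by a unitary so that $\norm{T_1-T_1^0}_2$ is as small as we wish. After this conjugation, each $T_i$ with $i\ge2$ is within $2\eps$ of $\mathcal V$. The unitary group has an operator-norm $\eps$-net of size $(C/\eps)^{n^2}$ \cite{Szarek}. The $\norm{\cdot}_2$-ball of radius $2$ in $\mathcal V$ has an $\eps$-net of size $(C/\eps)^{\dim\mathcal V}$. Therefore, for a constant $C'$ depending only on $m$,
\[
\mathbb K_{C'\eps}(X)\le\big(1+(m-1)(\vartheta+\eps)\big)\log(C/\eps).
\]
This proves $\delta_0(X)\le1+(m-1)\vartheta$. When $\vartheta=0$, it also proves strong $1$-boundedness.

\emph{Lower bound for the dimension.} Given $\cO$, choose $j$ so that the law of $X^{[j]}$ lies in $\cO$. A sample of $\mathbb P_{T_1}$ for the profile $\kappa_j+\eps^2$ is a sample for $\kappa_j$ plus $\eps$ times an independent GUE tuple. Truncating the spectra of the first summand at $\pm3$ moves it by $o(1)$ in $\norm{\cdot}_2$, because the limiting variables have norm $2$. Hence, if $T_1$ is a good enough microstate for $X_1$, then with high probability $(T_1,\dots,T_m)$ is within $m\eps$ of $\Gamma_3^{(n)}(\cO)$.

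The fiber estimate in Proposition~\ref{prop:band} now shows that the $m\eps$-neighborhood of $\Gamma_3^{(n)}(\cO)$ has normalized log-volume, in the $\limsup$, at least
\[
\chi(X_1)+\frac{m-1}2\int_G\log\big(2\pi e(\sigma_j+\eps^2)\big)\ge\chi(X_1)+\frac{m-1}2\int_G\log\big(2\pi e(\sigma+\eps^2)\big).
\]
A ball of radius $(m+1)\eps$ has normalized log-volume $m\log\eps+O(1)$. Thus
\[
\mathbb K_\eps(X)\ge m|\log\eps|+\frac{m-1}2\int_G\log(\sigma+\eps^2)-O(1).
\]
Dividing by $|\log\eps|$ and using dominated convergence gives $\delta_0(X)\ge m-(m-1)(1-\vartheta)$, as required.
\end{proof}

\section{Conclusion of the main proofs}\label{sec:conclusion}

\subsection{Entropies and dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Proposition~\ref{prop:mainmicro} gives embeddability and \eqref{eq:formulas}. The claims about $\norm{X}_2$ and $\chi(X_1)$ were proved after Lemma~\ref{lem:energy}. By Proposition~\ref{prop:mainFisher}, the hypotheses of Proposition~\ref{prop:criterion} hold for any sequence of admissible measures with $r\to\infty$. So $\liminf_r\chi^*(X)\ge h_m$, uniformly in $\nu$. The matching upper bound follows from (F3), since $X_2,\dots,X_m$ are standard semicircular elements. For each fixed $r$, finiteness of $\chi^*(X)$ follows from \eqref{eq:integrated} and (F1).
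\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Take $r$ large, and choose $\nu$ by Lemma~\ref{lem:admissible} with $\vartheta=(\delta-1)/(m-1)$. Rescale $X$ by a factor close to $1$ so that $\norm{X}_2^2\le m$. Then apply Theorem~\ref{thm:example}, (F3), and Proposition~\ref{prop:mainmicro}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
If $\norm{X}_2^2\le m$, then (F2) gives $\Phi^*(X+\sqrt tS)\ge m/(1+t)$, so $\chi^*(X)\le h_m$. Equality forces $(1+t)^{-1/2}(X+\sqrt tS)$ to be standard semicircular for almost every $t$. Then so is $X$, and $\chi(X)=h_m$. Together with $\chi\le\chi^*$, this shows that no other pairs occur. The pairs with $a=b$ are attained by $cS$ for $0\le c\le1$.

Let $a<b<h_m$. By \eqref{eq:limits}, we can fix $r$ so that for every admissible $\nu$,
\begin{equation}\label{eq:room}
\chi^*(X)-\tfrac m2\log(\norm{X}_2^2/m)>b.
\end{equation}
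Let $\rho$ be singular and admissible, and let $X^\theta$ correspond to $\nu=\theta\rho+(1-\theta)\,d\omega$ for $0<\theta\le1$. By \eqref{eq:formulas},
\[
\chi(X^\theta)=\chi(X_1)+(m-1)h_1+\tfrac{m-1}2\log(1-\theta).
\]
The gap $\chi^*(X^\theta)-\chi(X^\theta)$ tends to $0$ as $\theta\to0$, by (F3). By \eqref{eq:room}, it tends to $\infty$ as $\theta\to1$ and equals $\infty$ at $\theta=1$.

We claim that $\chi^*(X^\theta)$ is continuous in $\theta$. Let $\phi_i(t,u)$ be the squared norm of the $i$th conjugate variable of
\[
(X_1+\sqrt tS_1,\ X_2^1+\sqrt uS_2,\ \dots,\ X_m^1+\sqrt uS_m).
\]
By (F1), $\phi_i$ is nonincreasing in both arguments. With $u_\theta(t)=(1-\theta+t)/\theta$, we have
\[
\Phi^*(X^\theta+\sqrt tS)=\phi_1(t,u_\theta(t))+\theta^{-1}\sum_{i\ge2}\phi_i(t,u_\theta(t)).
\]
If $0<t_-<t<t_+$ and $\theta'$ is close to $\theta$, then $u_\theta(t_-)\le u_{\theta'}(t)\le u_\theta(t_+)$. Hence
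\[
\phi_i(t_+,u_\theta(t_+))\le\phi_i(t,u_{\theta'}(t))\le\phi_i(t_-,u_\theta(t_-)).
\]
A monotone function has only countably many discontinuities, so the Fisher information converges as $\theta'\to\theta$ for almost every $t$. The integrand defining $\chi^*$ is dominated uniformly in $\theta$: use \eqref{eq:smallt} for $t\le1$, and for $t\ge1$ it is $O(t^{-2})$ by (F1) and (F2). This proves the claim.

Therefore some $\theta\in(0,1]$ gives a gap of exactly $b-a$. Choose $c>0$ with $\chi^*(cX^\theta)=b$. Then $\chi(cX^\theta)=a$, and \eqref{eq:room} gives $\norm{cX^\theta}_2^2<m$.
\end{proof}

\subsection{Free Gibbs laws}

We use a one-level version of the construction. The clusters in the spectrum are made exponentially narrow, so that the associated one-variable variational problem is strictly concave.

\begin{proof}[Proof of Theorem~\ref{thm:Gibbs}]
Fix $\theta\in(0,1)$ with $-\frac{m-1}4\log(1-\theta^2)>c$. Let $r$ be large, and put
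\[
N=2^r,\qquad H=\{\pm1\}^{18r+1},\qquad M=N|H|=2N^{19},\qquad w=e^{-M/r},
\]
where $|H|$ now denotes cardinality. For each $\alpha\le N$, place $|H|$ equally spaced points $c_{\alpha,\omega}$, $\omega\in H$, in $[\lambda_\alpha,\lambda_\alpha+N^{-18})$. The spacing is $N^{-36}/2$. Let $F_{\alpha,\omega}$ and $F'_{\alpha,\omega}$ be the closed intervals of radii $w$ and $2w$ about $c_{\alpha,\omega}$, and let $F$ and $F'$ be their unions. Define
\[
\kappa=1+\theta\varphi_{9r}(\omega\omega')\quad\text{on }F'_{\alpha,\omega}\times F'_{\alpha',\omega'}.
\]
Let $\mu_*$ be normalized Lebesgue measure on $F$. Its cluster near each $\lambda_\alpha$ has energy at least $-37\log N-N/r-1$, so Lemma~\ref{lem:energy} applies to $\mu_*$.

\emph{Step 1: concavity.} Put $\Lambda(x,y)=\log|x-y|+\frac{m-1}2\log\kappa(x,y)$ and $W(x)=2\int\Lambda(x,y)\,d\mu_*(y)$. The function $W$ is continuous on $F'$. We claim that $\mu_*$ is the unique maximizer of
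\[
J(\mu)=\iint\Lambda\,d\mu\,d\mu-\int W\,d\mu
\]
among probability measures on $F$. For $\mu\ne\mu_*$ of finite energy and $\varpi=\mu-\mu_*$, we have $J(\mu)-J(\mu_*)=\iint\Lambda\,d\varpi\,d\varpi$.

Let $u(z)=\int\log|z-y|\,d\varpi(y)$. Since $\varpi$ has total mass zero, the classical energy identity \cite[Chapter I]{Landkof} reads
\[
-\iint\log|x-y|\,d\varpi\,d\varpi=\frac1{2\pi}\int_\C|\nabla u|^2>0.
\]
The annuli $w<|z-c_{\alpha,\omega}|<N^{-37}$ are disjoint. The flux of $\nabla u$ through each concentric circle in such an annulus is $2\pi\varpi(F_{\alpha,\omega})$. The Cauchy--Schwarz inequality on these circles gives
\[
-\iint\log|x-y|\,d\varpi\,d\varpi\ge\log\frac{N^{-37}}w\sum_{\alpha,\omega}\varpi(F_{\alpha,\omega})^2\ge\frac M{2r}\sum_{\alpha,\omega}\varpi(F_{\alpha,\omega})^2.
\]
On the other hand, $\log\kappa=\frac12\log(1-\theta^2)+\artanh(\theta)\varphi_{9r}(\omega\omega')$. The Fourier bound for $\varphi_{9r}$ yields
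\[
\iint\log\kappa\,d\varpi\,d\varpi\le\artanh(\theta)N^{-9}M\sum_{\alpha,\omega}\varpi(F_{\alpha,\omega})^2.
\]
For large $r$, we conclude that $\iint\Lambda\,d\varpi\,d\varpi\le\frac12\iint\log|x-y|\,d\varpi\,d\varpi<0$, proving the claim.

\emph{Step 2: polynomial potentials.} Keep $r$ fixed. Choose real symmetric polynomials $P_k\ge1/3$ on $\R^2$ that converge uniformly to $1/\kappa$ on $F'\times F'$. Choose real polynomials $W_k$, uniformly bounded below on $\R$, that converge uniformly to $W$ on $F'$. In both cases one can take a constant plus a square. Let
\[
q(x)=1+\eps\prod_{\alpha,\omega}\big((x-c_{\alpha,\omega})^2-w^2\big),
\]
with $\eps>0$ so small that $q>0$. Then $q<1$ in the interior of $F$ and $q>1$ off $F$. Let $V_k$ be the self-adjoint part of
\[
W_k(y_1)+q(y_1)^k+\frac12\sum_{i\ge2}y_i\,(P_k\#y_i).
\]
Apply Proposition~\ref{prop:band} with profile $1/P_k$. For any tuple $X$ whose first coordinate has spectral measure $\mu$, it gives
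\[
\chi(X)-\tau(V_k(X))\le J_k(\mu)+\text{const},\qquad J_k(\mu)=\iint\Lambda_k\,d\mu\,d\mu,
\]
where
\[
\Lambda_k(x,y)=\log|x-y|-\tfrac{m-1}2\log P_k(x,y)-\tfrac12(W_k+q^k)(x)-\tfrac12(W_k+q^k)(y).
\]
Equality holds for the band tuple with profile $1/P_k$. So if $\mu_k$ is a compactly supported maximizer of $J_k$, the band tuple with data $(\mu_k,1/P_k)$ maximizes $\chi-\tau(V_k)$.

\emph{Step 3: the maximizers.} Put $e_k(x)=\log(1+|x|)-\frac12q(x)^k$. These functions are bounded above uniformly in $k$, and $\Lambda_k(x,y)\le C+e_k(x)+e_k(y)$ with $C$ independent of $k$. By upper semicontinuity and tightness, $J_k$ has a maximizer $\mu_k$ among probability measures on $\R$, and
\[
J_k(\mu_k)\ge J_k(\mu_*)\to J(\mu_*).
\]
Varying the density of $\mu_k$ shows that $\int\Lambda_k(x,y)\,d\mu_k(y)=J_k(\mu_k)$ for $\mu_k$-almost every $x$. Hence $e_k$ is bounded below on the support of $\mu_k$, uniformly in $k$. It follows that this support eventually lies in any given neighborhood of $F$.

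If $\mu$ is a weak limit of a subsequence, then $\mu$ is carried by $F$, and $J(\mu)\ge\limsup J_k(\mu_k)\ge J(\mu_*)$ along that subsequence. By Step~1, $\mu=\mu_*$. Since $\Sigma$ is upper semicontinuous and $q^k\ge0$, the same inequalities force $\Sigma(\mu_k)\to\Sigma(\mu_*)$.

\emph{Step 4: the gap.} Let $X$ be the band tuple with data $(\mu_k,1/P_k)$, for large $k$. Let $D$ be spanned by the spectral projections $p_\alpha$ of $X_1$ for the sets $\bigcup_\omega F'_{\alpha,\omega}$. Then $\tau(p_\alpha)\ge1/(2N)$. On $\A=L^\infty(\mu_k)$, use the norm
\[
\norm{b}_\A=\norm{b}_\infty+N^9\norm{b-E_Db}_2.
\]
It is submultiplicative, because
\[
\norm{bb'-E_Db\,E_Db'}_2\le\norm{b}_\infty\norm{b'-E_Db'}_2+\norm{b'}_\infty\norm{b-E_Db}_2.
\]
Clearly $\norm{p_\alpha}_\A=1$, $E_D$ is contractive, and $\norm{X_1-E_DX_1}_\A\le4N^{-9}\le N^{-8}$.

Consider $\eta'=\eta-\tau$. For the limiting data $(\mu_*,\kappa)$, we have
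\[
\eta'E_D=0,\qquad\norm{\eta'}_{L^2\to L^\infty}\le\theta,\qquad\norm{\eta'}_{L^2\to L^2}\le\theta N^{-9}.
\]
As $k\to\infty$, the kernel $1/P_k$ converges uniformly to the step function $\kappa$, and the weights $\mu_k(F'_{\alpha,\omega})$ converge to $1/M$. So for large $k$,
\[
\norm{\eta'E_D}_{L^\infty\to L^\infty}\le N^{-18},\qquad\norm{\eta'}_{L^2\to L^\infty}\le1,\qquad\norm{\eta'}_{L^2\to L^2}\le N^{-9}.
\]
Splitting $b=E_Db+(b-E_Db)$ gives
\[
\norm{\eta'b}_\A\le2N^{-9}\norm{b}_\infty+2\norm{b-E_Db}_2\le N^{-8}\norm{b}_\A.
\]
Proposition~\ref{prop:key}, with $s\equiv1$, now shows that $\norm{\xi_i-Y_i/(1+t)}_2\le1/N$ for $t\ge1/N$ and $i\ge2$.

For large $k$, the profile lies between $(1-\theta)/2$ and $3$ on the support of $\mu_k\otimes\mu_k$. Thus $X$ is bounded independently of $r$, and each $X_i$ with $i\ge2$ has a free semicircular summand of variance $(1-\theta)/2$. By (F1), $\norm{\xi_i}_2^2\le2/(1-\theta)$ for all $t$.

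Finally, let $r\to\infty$ with $k=k(r)$ sufficiently large. All hypotheses of Proposition~\ref{prop:criterion} hold, so $\liminf_r\chi^*(X)\ge h_m$. Meanwhile, Proposition~\ref{prop:band} gives
\[
\chi(X)\to h_m+\tfrac{m-1}4\log(1-\theta^2)<h_m-c.
\]
For large $r$, the tuple $X$ and the potential $V_{k(r)}$ therefore have the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} S.~T. Belinschi and H. Bercovici, \emph{A property of free entropy}, Pacific J. Math. 211 (2003).

\bibitem{BCG} P. Biane, M. Capitaine, and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003).

\bibitem{Dab10} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. 258 (2010).

\bibitem{Dab16} Y. Dabrowski, \emph{A Laplace principle for Hermitian Brownian motion and free entropy I}, arXiv:1604.06420.

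\bibitem{Hayes} B. Hayes, \emph{$1$-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018).

\bibitem{HS} C. Houdayer and D. Shlyakhtenko, \emph{Strongly solid $\mathrm{II}_1$ factors with an exotic MASA}, Int. Math. Res. Not. (2011).

\bibitem{Jek20} D. Jekel, \emph{An elementary approach to free entropy theory for convex potentials}, Anal. PDE 13 (2020).

\bibitem{Jek26} D. Jekel, \emph{On counterexamples to the unification of free entropy}, arXiv:2610.27243.

\bibitem{JP} D. Jekel and J. Pi, \emph{An elementary proof of the inequality $\chi\le\chi^*$ for conditional free entropy}, Doc. Math. 29 (2024).

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{JungLemma} K. Jung, \emph{A free entropy dimension lemma}, Pacific J. Math. 211 (2003).

\bibitem{JungHyp} K. Jung, \emph{The free entropy dimension of hyperfinite von Neumann algebras}, Trans. Amer. Math. Soc. 355 (2003).

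\bibitem{Jung07} K. Jung, \emph{Strongly $1$-bounded von Neumann algebras}, Geom. Funct. Anal. 17 (2007).

\bibitem{Landkof} N.~S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem{OAI} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}, preprint (2026), github.com/openai/math.

\bibitem{OAIfree} OpenAI, \emph{An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.

\bibitem{Sh96} D. Shlyakhtenko, \emph{Random Gaussian band matrices and freeness with amalgamation}, Int. Math. Res. Not. (1996).

\bibitem{Sh99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem{Szarek} S.~J. Szarek, \emph{Metric entropy of homogeneous spaces}, Banach Center Publ. 43 (1998).

\bibitem{V2} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. 118 (1994).

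\bibitem{V3} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, III}, Geom. Funct. Anal. 6 (1996).

\bibitem{V5} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}, Invent. Math. 132 (1998).

\bibitem{V6} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, VI}, Adv. Math. 146 (1999).

\bibitem{Vsurvey} D. Voiculescu, \emph{Free entropy}, Bull. London Math. Soc. 34 (2002).

\end{thebibliography}

\end{document}
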